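\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\kb}{{\bar k}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
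\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\newtheorem{notation}[prop]{Notation}

\title[]{Rationality of sextic del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which smooth sextic del Pezzo fibrations over $\bP^1$ are rational over a given field of characteristic $0$. Such a threefold carries Brauer classes on a double cover and a triple cover of $\bP^1$. It is rational exactly when it has a rational point and each of the two classes either vanishes or lives on a curve of genus $1$. We also show that a twisted curve of genus at least $2$ embeds in the derived category of a rational threefold only if the twist comes from the ground field.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

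A threefold over a field $k$ may be rational over $\kb$ without being rational over $k$. Hassett and Tschinkel \cite{htquadrics} and Benoist and Wittenberg \cite{bw} found that torsors under the intermediate Jacobian can detect the difference. Their method has led to rationality criteria for Fano threefolds \cite{ht18,kp,kp2} and for some conic bundles \cite{fjsvv}. This paper gives a complete criterion for fibrations in del Pezzo surfaces of degree $6$, which, unlike Fano threefolds, form infinitely many deformation families.

Throughout, $k$ has characteristic $0$. A \emph{sextic del Pezzo fibration} over $k$ is a morphism $f\colon X\to\bP^1$ with geometrically connected fibers, where $X$ is a smooth projective threefold, $X_\kb$ has Picard rank $2$, the class $-K_X$ is $f$-ample, and the generic fiber $S$ has degree $6$. In other words, $X_\kb\to\bP^1$ is a smooth Mori fiber space of degree $6$. Over $\kb$ there is always a section, and $X_\kb$ is rational.

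A smooth geometric fiber of $f$ has two blowdowns to $\bP^2$ and three conic bundle structures. These define smooth projective curves $C_2$ and $C_3$, of degrees $2$ and $3$ over $\bP^1$, together with Brauer classes
\[
\beta_2\in\Br(C_2)[3]\qquad\text{and}\qquad\beta_3\in\Br(C_3)[2].
\]
Both classes vanish if and only if $f$ has a section over $k$, and then $X$ is $k$-rational by a classical construction. We show that the converse holds unless a curve of genus $1$ is involved, and that a class on such a curve never obstructs rationality:

\begin{theo}\label{theo:main}
Let $X\to\bP^1$ be a sextic del Pezzo fibration over a field $k$ of characteristic $0$. Then $X$ is rational over $k$ if and only if
\begin{enumerate}
    \item $X(k)\neq\emptyset$,
    \item $\beta_2=0$ or $C_2$ has genus $1$, and
    \item $\beta_3=0$ or $C_3$ has genus $1$.
\end{enumerate}
In particular, if neither curve has genus $1$, then $X$ is rational over $k$ if and only if the fibration has a section over $k$.
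\end{theo}

No generality assumption is made on $X$ or on its singular fibers. The closest earlier results concern prime Fano threefolds. Those of degree $18$ with a general point, and those of degree $16$ with a general conic, are birational to sextic del Pezzo fibrations for which $(g(C_2),g(C_3))$ is $(2,0)$ and $(0,3)$, respectively. Their rationality was decided by Kuznetsov and Prokhorov \cite{kp} and, in degree $18$, by Hassett and Tschinkel \cite{ht18}.

The pairs $(C_2,\beta_2)$ and $(C_3,\beta_3)$ also appear in Kuznetsov's semiorthogonal decomposition of a family of sextic del Pezzo surfaces with du Val singularities \cite{kuzsextic}. His proposal in \cite{kuzview} suggests that twisted components of this kind should obstruct rationality. The argument that proves necessity in Theorem~\ref{theo:main} confirms this for arbitrary threefolds, up to classes coming from the ground field:

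\begin{theo}\label{theo:twisted}
Let $X$ be a smooth projective $k$-rational threefold, let $C$ be a smooth projective geometrically connected curve of genus at least $2$ over $k$, and let $\beta\in\Br(C)$. If there is a fully faithful Fourier--Mukai functor $D^b(C,\beta)\to D^b(X)$ over $k$, then $\beta$ lies in the image of $\Br(k)$.
\end{theo}

The proof combines the torsor obstruction of \cite{htquadrics,bw} with the fact that fully faithful functors respect polarized intermediate Jacobians, for which see \cite{bt} and \cite{kp}.

Sufficiency in Theorem~\ref{theo:main} requires rationality constructions that do not preserve the fibration. If one class is nonzero, we split it by an extension $k'/k$ of degree $3$ or $2$ and map $X$ birationally onto $\Res_{k'/k}\bP^1$ or onto a unitary flag threefold. If both are nonzero, every multisection has degree divisible by $6$, and this forces $-K_X$ to be nef. Possibly after a deformation, the anticanonical model is then a six-nodal degeneration of a prime Fano threefold of degree $12$, and we conclude by specialization.

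Section~\ref{sect:classes} constructs the two Brauer classes and establishes their basic properties. Section~\ref{sect:obstruction} proves Theorem~\ref{theo:twisted} and the irrationality statement in Theorem~\ref{theo:main}, and Section~\ref{sect:constructions} gives the rationality constructions.

\section{The Brauer classes of a sextic del Pezzo fibration}\label{sect:classes}

The two classes play symmetric roles in most of our arguments, so we treat them together.

\begin{notation}
The pair $(m,n)$ always stands for either $(2,3)$ or $(3,2)$.
\end{notation}

\subsection{Sextic del Pezzo surfaces}

Let $S$ be a del Pezzo surface of degree $6$ over a field $F$ of characteristic $0$. We recall some facts from \cite{corn,blunk,ahtv}. The six lines on $S_{\bar F}$ form an anticanonical hexagon, whose complement descends to an open set $S^\circ\subset S$. Put
\[
\Lambda_m=\{h\in\Pic(S_{\bar F})\;|\;-K_S.h=n,\ h^2=n-2\}.
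\]
This set has $m$ elements, and their sum is $-K_S$. Each $h\in\Lambda_m$ defines a morphism $S_{\bar F}\to\bP^{n-1}$, and the product of these $m$ morphisms is a closed embedding. Distinct classes $h,h'\in\Lambda_m$ satisfy $h.h'=n-1$, and the line bundle $\cO(h-h')$ has no cohomology. A class in $\Lambda_2$ and a class in $\Lambda_3$ have intersection number $1$.

Let $M_m$ be the \'etale $F$-algebra of degree $m$ corresponding to the Galois set $\Lambda_m$. Over $M_m$ there is a tautological Galois-invariant divisor class. We let $\beta_m\in\Br(M_m)$ be the obstruction to representing it by a line bundle on $S_{M_m}$.

\begin{lemm}\label{lemm:basic}
The classes $\beta_2$ and $\beta_3$ have the following properties.
\begin{enumerate}
    \item[(i)] The index of $\beta_m$ divides $n$, and its corestriction to $F$ is zero.
    \item[(ii)] If $E/F$ is a field extension with $S(E)\neq\emptyset$, then $\beta_m$ vanishes in $\Br(M_m\otimes_FE)$.
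    \item[(iii)] If $\beta_2=0$ and $\beta_3=0$, then $S$ is $F$-rational.
    \item[(iv)] If $\beta_m\neq0$, then $n$ divides the degree of every closed point of $S$.
\end{enumerate}
\end{lemm}
\begin{proof}
Up to sign, $\beta_m$ is the class of the Severi--Brauer variety of dimension $n-1$ given by the tautological linear system. The obstruction map commutes with corestriction, and the sum of the classes in $\Lambda_m$ is represented by the line bundle $\omega_S^{-1}$. This proves (i). On a projective variety with a rational point, every Galois-invariant divisor class is represented by a line bundle, which gives (ii). Part (iii) is contained in \cite[Prop. 8]{ahtv}. Part (iv) follows from (i) and (ii) by restriction and corestriction.
\end{proof}

\subsection{Norm equations and links}

When one of the two classes vanishes, $S$ is described by a norm equation.

\begin{lemm}\label{lemm:norm}
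Suppose $\beta_n=0$. Then there are an \'etale $F$-algebra $M$ of degree $m$ and an element $a\in M^\times$ such that $S^\circ$ is isomorphic to the fiber over $a$ of the norm map
\[
\Nm\colon\Res_{M_n/F}(U_{M_n})\to U,\qquad\text{where }U=\Res_{M/F}(\Gm)/\Gm.
\]
Viewing $U$ as an open subset of the projective space of lines in $M$, this isomorphism is given by the linear systems in $\Lambda_n$. The algebras $M$ and $M_m$ become isomorphic over any field that splits $M_n$.
\end{lemm}
\begin{proof}
Let $J$ be the set of partitions of the hexagon into $n$ chains of $m$ consecutive lines. It has $m$ elements, and we let $M$ be the corresponding \'etale algebra. If $m=3$, then both $J$ and $\Lambda_3$ are identified with the set of pairs of opposite sides. If $m=2$, then the characters by which the symmetry group of the hexagon acts on $J$ and on $\Lambda_2$ differ by the sign of its action on $\Lambda_3$. This proves the last assertion.

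For $i\in\Lambda_n$ and $j\in J$, exactly one chain $D_{ij}$ of the partition $j$ has class $i$. Since $\beta_n=0$, the tautological class is a line bundle on $S_{M_n}$. We may therefore choose sections $z_{ij}$ with divisors $D_{ij}$, compatibly with the Galois action. They define a morphism
\[
z\colon S^\circ\to\Res_{M_n/F}(U_{M_n}).
\]
For every $j$, the divisor of $\prod_iz_{ij}$ is the hexagon. Hence $\Nm(z)$ is a constant in $U(F)=M^\times/F^\times$, represented by some $a$.

Over $\bar F$, forgetting one factor identifies the fiber over $a$ with $U^{n-1}$. The resulting map $S^\circ\to U^{n-1}$ is the restriction of a toric blowdown to $\bP^2$ or to $\bP^1\times\bP^1$, so it is an isomorphism.
\end{proof}

The algebra $M_n$ can then be changed by a birational map. The maps we use are the classical Sarkisov links at points of degree $2$ and $3$; see \cite{iskovskikh}, and \cite{ky} for a detailed study of their effect on Brauer classes.

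\begin{lemm}\label{lemm:link}
Suppose $\beta_n=0$, and let $E/F$ be a field extension of degree $n$ such that $\beta_m$ vanishes over $M_m\otimes_FE$. Then $S$ is $F$-birational to a sextic del Pezzo surface $S'$ whose invariants satisfy $M_m'\simeq M_m$, $M_n'\simeq E$, and $\beta_n'=0$.
\end{lemm}
\begin{proof}
By Lemma~\ref{lemm:basic} (iii), $S_E$ is $E$-rational, so $\Res_{E/F}(S_E)$ has a dense set of $F$-points. Thus $S$ has a closed point with residue field $E$ whose blowup $Y$ is a del Pezzo surface of degree $6-n$. Let $e_1,\dots,e_n$ be the geometric exceptional curves.

For $i\in\Lambda_n$, put $r_i=-K_Y-i$. Using $m+n=5$, we compute
\[
-K_Y.r_i=1,\qquad r_i^2=-1,\qquad r_i.r_{i'}=0\quad\text{for }i\neq i'.
\]
So the $r_i$ are the classes of a Galois-stable set of $n$ disjoint lines. Contracting them gives a sextic del Pezzo surface $S'$. The classes $-K_Y-e_j$, and the classes $-(n-1)K_Y-h$ for $h\in\Lambda_m$, are orthogonal to all the $r_i$. Computing their degrees and squares shows that they form the sets $\Lambda'_n$ and $\Lambda'_m$, respectively. This identifies $M'_n$ and $M'_m$. Finally, $-K_Y-e_1$ is the class of a divisor defined over $E$, so $\beta'_n=0$.
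\end{proof}

\subsection{Twisted line bundles on curves}\label{subsect:twisted}

Let $C$ be a smooth projective geometrically connected curve over $k$. We call $\beta\in\Br(C)$ \emph{constant} if it comes from $\Br(k)$. Let $\cA$ be an Azumaya algebra of degree $d$ with class $\beta$. By Tsen's theorem, $\cA_\kb\simeq\End(V)$ for a vector bundle $V$ on $C_\kb$.

Write $P(\cA)$ for the set of isomorphism classes of left $\cA_\kb$-modules that are locally free of rank $d$ over $\cO$. These are the modules $V\otimes L$ with $L\in\Pic(C_\kb)$, so $P(\cA)$ is a $\Pic(C_\kb)$-torsor with a compatible Galois action. Up to sign, its class is the image of $\beta$ in the exact sequence
\[
\Br(k)\longrightarrow\Br(C)\longrightarrow H^1(k,\Pic(C_\kb)).
\]
Therefore $\beta$ is constant if and only if $P(\cA)$ has a Galois-invariant element. The orbits of $\Pic^0(C_\kb)$ on $P(\cA)$ are distinguished by the degree of the underlying vector bundle, so each orbit is Galois-stable. In particular, every Brauer class on a curve of genus $0$ is constant.

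\subsection{The two covers of the line}

From now on, $F=k(t)$.

\begin{lemm}\label{lemm:unramified}
Let $S$ be a sextic del Pezzo surface over $F$. Suppose that $M_m$ is the function field of a smooth projective geometrically connected curve $C_m$ over $k$.
\begin{enumerate}
    \item[(i)] If $S$ is birational to the generic fiber of a flat morphism of varieties $X\to\bP^1$ with geometrically integral fibers, then $\beta_m\in\Br(C_m)$.
    \item[(ii)] If $\beta_m$ is constant, then $\beta_m=0$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $P$ be a closed point of $C_m$. The local ring of $X\times_{\bP^1}C_m$ at the generic point of the fiber over $P$ is a discrete valuation ring of ramification index $1$ over $\cO_{C_m,P}$, and $k(P)$ is algebraically closed in its residue field. By Lemma~\ref{lemm:basic} (ii), $\beta_m$ vanishes over the fraction field of this ring. So the residue of $\beta_m$ at $P$ is zero, proving (i).

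If $\beta_m$ is the restriction of $\alpha\in\Br(k)$, then its corestriction to $F$ is $m\alpha_F$. By Lemma~\ref{lemm:basic} (i), $\beta_m$ is then killed by both $m$ and $n$, proving (ii).
\end{proof}

\begin{prop}\label{prop:covers}
Let $f\colon X\to\bP^1$ be a sextic del Pezzo fibration with generic fiber $S$. Then
\begin{enumerate}
    \item[(i)] the fibers of $f$ are geometrically integral, and $\Pic(S_{\kb(t)})=\bZ K_S$;
    \item[(ii)] $M_m$ is the function field of a smooth projective geometrically connected curve $C_m$, and $\beta_m\in\Br(C_m)$;
    \item[(iii)] if $X(k)\neq\emptyset$, there are a finite extension $k_1/k$ of degree prime to $n$ and a point $P\in C_m(k_1)$ with $\beta_m(P)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The fibers are geometrically integral by \cite[Thm. 3.5]{mori}. The group $\Pic(S_{\kb(t)})$ is free of rank $1$, and $K_S$ is primitive because $K_S^2$ is squarefree. This gives (i).

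Since $\Br(\kb(t))=0$, the sum of any orbit of $\Gal(\bar F/\kb(t))$ on $\Lambda_m$ lies in $\bZ K_S$. Its anticanonical degree is then divisible by $6$, so the orbit is all of $\Lambda_m$. Together with Lemma~\ref{lemm:unramified} (i), this gives (ii).

For (iii), use the smoothness of $X$ to extend a $k$-point to a $k[[s]]$-point whose image in $\bP^1$ is not constant. We obtain an embedding $F\subset k((s))$ and a $k((s))$-point of $S$, so $\beta_m$ vanishes over $M_m\otimes_Fk((s))$. This algebra has degree $m$, so one of its field factors has degree prime to $n$. Let $R$ be the valuation ring of that factor and $k_1$ its residue field. We have an $R$-point of $C_m$, on which $\beta_m$ vanishes because $\Br(R)$ injects into the Brauer group of its fraction field. Its reduction is the required point $P$.
\end{proof}

\section{Twisted curves in rational threefolds}\label{sect:obstruction}

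\subsection{The torsor obstruction for Fourier--Mukai functors}

Let $Z$ and $Z'$ be smooth projective connected curves over $\kb$, and let $\Theta\colon D^b(Z)\to D^b(Z')$ be a Fourier--Mukai functor. The determinant of its kernel is a line bundle on $Z\times Z'$, so it induces a homomorphism $\Theta_J\colon\Pic^0_Z\to\Pic^0_{Z'}$. Explicitly,
\[
\Theta_J(\cO(x-y))=\det\Theta(\cO_x)\otimes\det\Theta(\cO_y)^{-1}.
\]
By additivity of determinants, for any line bundle $L$ and any $\xi\in\Pic^0(Z)$,
\begin{equation}\label{eq:det}
\det\Theta(L\otimes\xi)=\det\Theta(L)\otimes\Theta_J(\xi).
\end{equation}

Now let $C$, $\beta$, and $\cA$ be as in Section~\ref{subsect:twisted}, and identify $D^b(C,\beta)$ with the derived category of coherent left $\cA$-modules. A Fourier--Mukai functor $\Phi\colon D^b(C,\beta)\to D^b(X)$ is given by a bounded complex of coherent right $\cA$-modules on $C\times X$. Over $\kb$, the Morita equivalence $L\mapsto V\otimes L$ turns it into an ordinary Fourier--Mukai functor $\bar\Phi\colon D^b(C_\kb)\to D^b(X_\kb)$. We denote right adjoints by a superscript $!$.

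\begin{prop}\label{prop:obstruction}
Let $X$ be a smooth projective $k$-rational threefold, and suppose $g(C)\ge2$. If there is a Fourier--Mukai functor $\Phi\colon D^b(C,\beta)\to D^b(X)$ over $k$ with $(\bar\Phi^!\bar\Phi)_J=\id$, then $\beta$ is constant.
\end{prop}
\begin{proof}
Resolving a birational map $\bP^3\dashrightarrow X$ gives a birational morphism $X'\to X$, where $X'$ is obtained from $\bP^3$ by blowing up smooth centers defined over $k$. Derived pullback to $X'$ is fully faithful, so we may assume $X=X'$.

Let $Z_1,\dots,Z_r$ be the geometric components of the one-dimensional centers. For each $j$, define $\Phi_j\colon D^b(Z_j)\to D^b(X_\kb)$ by pulling back to the exceptional divisor, pushing forward into the corresponding blowup, and pulling back to $X_\kb$. The Galois group permutes the pairs $(Z_j,\Phi_j)$. Put
\[
\varphi_j=(\Phi_j^!\bar\Phi)_J\colon\Pic^0_{C_\kb}\to\Pic^0_{Z_j}.
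\]

We first show that one $\varphi_j$ is an isomorphism of principally polarized abelian varieties and that the others are zero. We use $\ell$-adic cohomology over $\kb$, omit Tate twists, and write $\dagger$ for adjoints with respect to cup product. For a Fourier--Mukai functor $\Psi$ from a curve $Z$ to $X_\kb$, let $[\Psi]\colon H^1(Z)\to H^3(X_\kb)$ be the map induced by $\ch_2$ of its kernel. The kernel of $\Psi^!$ is the dual kernel tensored with $\omega_Z[1]$, and $X_\kb$ has odd cohomology only in degree $3$. So Grothendieck--Riemann--Roch shows that, for two such functors, $(\Psi'^{\,!}\Psi)_J$ acts on $H^1$ as $-[\Psi']^\dagger[\Psi]$.

By the blowup formula, $H^3(X_\kb)$ is the orthogonal direct sum of the images of the $[\Phi_j]$, and $[\Phi_j]^\dagger[\Phi_j]=-\id$. Hence $\sum_j[\Phi_j][\Phi_j]^\dagger=-\id$, and
\[
\sum_j\varphi_j^\dagger\varphi_j=\sum_j[\bar\Phi]^\dagger[\Phi_j][\Phi_j]^\dagger[\bar\Phi]=-[\bar\Phi]^\dagger[\bar\Phi]=\id.
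\]
Each $\varphi_j^\dagger\varphi_j$ is symmetric and positive semidefinite for the Rosati involution. Its eigenvalues are therefore algebraic integers with all conjugates in $[0,1]$, so they equal $0$ or $1$, and $\varphi_j^\dagger\varphi_j$ is idempotent. The Jacobian of a connected curve is indecomposable as a principally polarized abelian variety, so its only symmetric idempotents are $0$ and $\id$. Thus $\varphi_j^\dagger\varphi_j=\id$ for exactly one $j$, and the other $\varphi_j$ vanish. For this $j$, the nonzero symmetric idempotent $\varphi_j\varphi_j^\dagger$ is also the identity, proving the claim.

Now consider the maps
\[
u_j\colon P(\cA)\to\Pic(Z_j),\qquad\cM\mapsto\det\Phi_j^!\Phi_\kb(\cM).
\]
They do not depend on the Morita equivalence, and they satisfy $\sigma(u_j(\cM))=u_{\sigma(j)}(\sigma\cM)$ for $\sigma\in\Gal(\kb/k)$. By \eqref{eq:det}, we have $u_j(\cM\otimes\xi)=u_j(\cM)\otimes\varphi_j(\xi)$. It follows that the distinguished index $j$ is Galois-invariant, that $Z=Z_j$ and $\varphi=\varphi_j$ are defined over $k$, and that $u=u_j$ is Galois-equivariant.

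By the Torelli theorem over $k$ \cite{serre}, there are a $k$-isomorphism $\iota\colon C\to Z$ and a sign $\epsilon=\pm1$ such that $\iota^*\circ\varphi=\epsilon\id$. The map
\[
P(\cA)\to P(\cA),\qquad\cM\mapsto\cM\otimes\iota^*u(\cM)^{-\epsilon}
\]
is then Galois-equivariant and constant on each orbit of $\Pic^0(C_\kb)$. These orbits are Galois-stable, so every value of the map is Galois-invariant. Hence $\beta$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:twisted}]
A fully faithful Fourier--Mukai functor remains fully faithful after extension of scalars. So $\bar\Phi^!\bar\Phi$ is isomorphic to the identity, and Proposition~\ref{prop:obstruction} applies.
\end{proof}

\subsection{Irrationality of sextic del Pezzo fibrations}

The hypothesis of Proposition~\ref{prop:obstruction} can be checked at general points of $C$. This lets us apply it without any information about singular fibers.

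\begin{prop}\label{prop:irrational}
Let $S$ be a sextic del Pezzo surface over $F=k(t)$. Suppose that $M_m$ is the function field of a smooth projective geometrically connected curve $C$ of genus at least $2$, and that $\beta_m$ is a nonzero element of $\Br(C)$. Then $F(S)$ is not purely transcendental over $k$.
\end{prop}
\begin{proof}
Choose a smooth projective threefold $X\to\bP^1$ with generic fiber $S$. By the definition of $\beta_m$, there is an Azumaya algebra $\cA$ on $C$ of class $\pm\beta_m$, and there is a right $\cA$-module on $S_{M_m}$ that is geometrically a sum of $\deg\cA$ copies of the tautological line bundle. Extend this module to a coherent right $\cA$-module on $C\times_{\bP^1}X\subset C\times X$, and let $\Phi$ be the functor with this kernel.

Let $p\in\bP^1(\kb)$ be general. The points $c\in C(\kb)$ over $p$ correspond to the classes $h_c\in\Lambda_m$ on the smooth fiber $X_p$, and
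\[
\bar\Phi(\cO_c)\simeq\cO_{X_p}(h_c),\qquad\bar\Phi(\cO_C)|_{X_p}\simeq\bigoplus_{c'\mapsto p}\cO_{X_p}(h_{c'}).
\]
Fix such a point $c$. We claim that for all $c'\neq c$,
\[
\operatorname{Ext}^*(\cO_{c'},\bar\Phi^!\bar\Phi\cO_c)=\operatorname{Ext}^*(\bar\Phi\cO_{c'},\bar\Phi\cO_c)=0.
\]
If $c'$ does not lie over $p$, the two objects on $X_\kb$ have disjoint supports. If it does, the claim holds because $X_p$ has trivial normal bundle and $\cO(h_c-h_{c'})$ has no cohomology.

So $\bar\Phi^!\bar\Phi\cO_c$ is supported at $c$. Its Euler characteristic is
\[
\chi(\bar\Phi\cO_C,\bar\Phi\cO_c)=\sum_{c'\mapsto p}\chi(X_p,\cO(h_c-h_{c'}))=1,
\]
so its determinant is $\cO(c)$. This holds for all but finitely many $c$, and therefore $(\bar\Phi^!\bar\Phi)_J=\id$. If $X$ were $k$-rational, then $\beta_m$ would be constant by Proposition~\ref{prop:obstruction}, and hence zero by Lemma~\ref{lemm:unramified} (ii).
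\end{proof}

\begin{exam}\label{exam:norm}
Let $k=\bQ$ and $L=F[u]/(u^3-u-t^3)$. The equation $\Nm_{L/F}(x+yu+zu^2)=2$ defines the affine threefold
\[
x^3+t^3y^3+t^6z^3+2x^2z-xy^2+xz^2-3t^3xyz-t^3yz^2=2.
\]
It has the smooth point $(x,y,z,t)=(2,0,-1,0)$, and we claim that it is not rational over $\bQ$.

The closure $S$ of its generic fiber in $\Res_{L/F}\bP^1$ is a sextic del Pezzo surface with $M_3=L$ and $\beta_3=0$. The Galois group fixes both partitions of the hexagon into three chains. By the proof of Lemma~\ref{lemm:norm}, $M_2$ is therefore the discriminant algebra of $L$, and $C_2$ is the genus $2$ curve $w^2=4-27t^6$.

The cover $\pi\colon C_3\to\bP^1$ is nowhere totally ramified. So the norm equation cuts out, in the total space of $\pi_*\cO_{C_3}$, a flat family whose geometric fibers are the integral surfaces $x_1x_2x_3=2$ or $x_1^2x_2=2$ in $\bA^3$. Thus $\beta_2\in\Br(C_2)$ by Lemma~\ref{lemm:unramified}.

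If $2$ were a norm from $L$, then specializing at $t=1$ would make it a norm from the cubic field $\bQ[u]/(u^3-u-1)$. This is impossible because $2$ is inert in that field. Hence $S$ is not $F$-rational, so $\beta_2\neq0$, and Proposition~\ref{prop:irrational} applies.
\end{exam}

\section{Rationality constructions in genus one}\label{sect:constructions}

\subsection{One nonzero class}

We begin by splitting the nonzero class with an extension of the ground field. For related results on Brauer classes on curves of genus $1$, see \cite{ck}.

\begin{lemm}\label{lemm:split}
Let $C$ be a curve of genus $1$ over $k$, and let $\beta\in\Br(C)$ have index $n$ over $k(C)$. Suppose $\beta(P)=0$ for some $P\in C(k_1)$, where $[k_1:k]$ is prime to $n$. Then $\beta$ vanishes on $C_{k'}$ for some field extension $k'/k$ of degree $n$.
\end{lemm}
\begin{proof}
The map $H^1(k,\Pic^0_C)\to H^1(k,\Pic(C_\kb))$ is surjective. Its kernel is generated by $[\Pic^1_C]$, so it is killed by $[k_1:k]$. Hence the image of $\beta$ lifts to the class of a $\Pic^0_C$-torsor $T$ with $n[T]=0$. We show that $T$ has a divisor of degree $n$.

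Represent $\beta$ by an Azumaya algebra $\cA$ of degree $n$. Over $k_1$ the map above is an isomorphism, so the curve $T_{k_1}$ parametrizes the modules in one $\Pic^0$-orbit of $P(\cA)$. Since $\cA|_P$ is a matrix algebra, the fiber at $P$ of any such module is the tensor product of the standard module with a line. Trivializing this line removes the automorphisms of the module. So there is a universal module $\cM$ on $(C\times T)_{k_1}$ that is trivial along $\{P\}\times T$.

Over $\kb$, the module $\cM$ is the tensor product of a rank $n$ bundle on $C$ with the normalized Poincar\'e bundle. By Grothendieck--Riemann--Roch, the determinant of its derived pushforward to $T_{k_1}$ has degree $-n$. Thus the index of $T$ divides $n[k_1:k]$. The index has the same prime factors as the order of $[T]$, so it divides $n$.

By Riemann--Roch, $T$ has a point over a field $k'$ of degree at most $n$. Over $k'$ the class $\beta$ is constant. Since it vanishes at $P$, it is killed by $[k_1:k]$ as well as by $n$, so it is zero. Finally, $\beta$ has order $n$ over $k$, which forces $[k':k]=n$.
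\end{proof}

\begin{prop}\label{prop:one}
Let $X\to\bP^1$ be a sextic del Pezzo fibration with $X(k)\neq\emptyset$. If $\beta_n=0$ and $C_m$ has genus $1$, then $X$ is rational over $k$.
\end{prop}
\begin{proof}
By Lemma~\ref{lemm:basic} (iii), we may assume $\beta_m\neq0$, so that $S(F)=\emptyset$. Proposition~\ref{prop:covers} (iii) and Lemma~\ref{lemm:split} provide an extension $k'/k$ of degree $n$ that splits $\beta_m$. Put $E=k'(t)$, and let $S'$ be the surface given by Lemma~\ref{lemm:link}.

By Lemma~\ref{lemm:norm}, the open set $S'^\circ$ is defined by an equation $\Nm(z)=a$ in the torus $U=\Res_{M/F}(\Gm)/\Gm$, where $\Nm$ is now the norm of $k'/k$. The algebras $M$ and $M_m$ are isomorphic over $\kb(t)$. Therefore $M=k(C)$ for a curve $C$ of genus $1$ with a map $\pi\colon C\to\bP^1$ of degree $m$. We will use the Riemann--Roch theorem on $C$ to make the equation linear in $t$.

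First, we normalize the divisor of $a$. The generic point of $S'$ gives an identity $a=\lambda\Nm(z)$, where $\lambda$ is a rational function on $X$ and $z$ is a rational function on $X\times_{\bP^1}C_{k'}$. The fibers of $X\to\bP^1$ are geometrically integral. So taking orders of vanishing along fibers turns this identity into
\[
\dv(a)=\pi^*B+\Nm(D),
\]
where $B$ is the divisor on $\bP^1$ recording the orders of $\lambda$, and $D$ is the divisor on $C_{k'}$ recording those of $z$.

Taking degrees gives $m\deg_kB+n\deg_{k'}D=0$, so $\deg_kB=-nd$ and $\deg_{k'}D=md$ for some integer $d$. After replacing $D$ by $D-d\pi^*(\infty)$ and $B$ by $B+nd(\infty)$, both divisors have degree $0$. Then $B$ is principal. Rescaling $a$ by an element of $F^\times$, we obtain $\dv(a)=\Nm(D)$.

The divisor $D$ is not principal, since otherwise $S'$, and hence $S$, would have an $F$-point. As $C$ has genus $1$, the line bundle $\cO(-D)$ has no cohomology, so $\pi_*\cO(-D)\simeq\cO(-1)^{\oplus m}$. It follows that
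\[
V=H^0(C_{k'},\cO(\pi^*(\infty)-D))\subset k'(C)
\]
has dimension $m$ over $k'$, and that $V\otimes_{k'}E=M\otimes_FE$. Let $\bP(V)$ be the space of lines in $V$, and put $W=\Res_{k'/k}\bP(V)$. Then $\Res_{E/F}(U_E)$ is an open subset of $W_F$, and $S'^\circ$ is cut out in it by the vanishing of the image of $\Nm(z)/a$ in $M/F$.

For $z\in V$, the function $\Nm(z)/a$ has poles bounded by $n\pi^*(\infty)$. Its image in $M/F$ is therefore a global section of $\cT(n)$, where $\cT=\pi_*\cO_C/\cO_{\bP^1}$. The bundle $\cT$ has rank $m-1$, has no sections, and satisfies $\chi(\cT)=-1$. Hence $\cT(n)\simeq\cO(1)$ if $m=2$, and $\cT(n)\simeq\cO\oplus\cO(1)$ if $m=3$. So the equations of $S'^\circ$ take the form
\begin{align*}
g_1+tg_2&=0&&\text{if }m=2,\\
g_0=g_1+tg_2&=0&&\text{if }m=3,
\end{align*}
where the $g_i$ are forms on $W$, defined over $k$, that are linear in each conjugate of $z$.

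Let $\Sigma\subset W\times\bP^1$ be the closure of $S'^\circ$. This is a threefold birational to $X$. Let $W'$ be its image in $W$. The closure of $S'^\circ$ in $W_F$ is $S'$. If $W'$ were a surface, we would have $S'\simeq W'_F$, and all the lines of $S'$ would be defined over $\kb(t)$. This contradicts the geometric connectedness of $C_m$. So $W'$ is a threefold.

The form $g_2$ does not vanish identically on $W'$. Otherwise all the $g_i$ would, and the surface $S'^\circ$ would contain a dense open subset of $W'_F$. Thus $t=-g_1/g_2$ is a rational function on $W'$, and $\Sigma\to W'$ is birational.

If $m=2$, then $W'=W=\Res_{k'/k}\bP^1$, which is rational. If $m=3$, then $g_0$ is a hermitian form on $V$ for the quadratic extension $k'/k$. It comes from a nonzero $F$-linear form on $M$, so
\[
g_0(z)=\Tr_{M/F}(\mu\Nm(z)/a)
\]
for some nonzero $\mu\in M$. Since $M$ is a field, $g_0$ is nondegenerate. The hypersurface $g_0=0$ is then a form of the flag threefold in $\bP^2\times\bP^2$, so it equals $W'$. By the Lang--Nishimura lemma, $W'$ has a $k$-point. So $g_0$ is isotropic, and in suitable coordinates
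\[
g_0=z_1\bar z_3+\bar z_1z_3+cz_2\bar z_2
\]
with $c\in k^\times$. Setting $z_3=1$ and solving for the trace of $z_1$ shows that $W'$ contains an open subset isomorphic to $\bA^3$.
\end{proof}

\subsection{Two nonzero classes}

The remaining case is proved by specialization, a technique also used in \cite{ht18} to remove generality assumptions. We need the following three results.

\begin{theo}[{\cite[Thm. A]{fukuoka}}]\label{theo:fukuoka}
Every sextic del Pezzo fibration $X\to\bP^1$ satisfies
\[
(-K_X)^3=22-6g(C_2)-4g(C_3).
\]
\end{theo}

\begin{theo}[{\cite[Thm. 1.1]{kp}}]\label{theo:kp}
Over a field of characteristic $0$, a smooth Fano threefold of geometric Picard rank $1$ and anticanonical degree $12$ is rational if it has a rational point.
\end{theo}

\begin{theo}[{\cite[Sect. 3]{kt}}]\label{theo:kt}
Let $\cY$ be a regular scheme, proper and flat over $k[[s]]$, whose special fiber has simple normal crossings support with components $D_i$ for $i\in I$. Then the element
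\[
\sum_{\emptyset\neq J\subset I}(-1)^{|J|-1}\Big[\bigcap_{j\in J}D_j\times\bA^{|J|-1}\Big]
\]
of the free abelian group on birational types of integral $k$-varieties depends only on the birational type of the generic fiber.
\end{theo}

\begin{coro}\label{coro:specialize}
Let $\cY$ be projective and flat over $k[[s]]$, with smooth $k((s))$-rational generic fiber and geometrically integral special fiber $Y$. Suppose that the singular locus of $Y$ is finite and has no $k$-point. Then $Y$ is rational over $k$.
\end{coro}
\begin{proof}
Choose a resolution of $\cY$ with simple normal crossings special fiber that is an isomorphism away from the singular points of $Y$. By Theorem~\ref{theo:kt}, the associated sum equals the class of projective space. The proper transform of $Y$ contributes $[Y]$. Every other stratum lies over a singular point of $Y$, so it is not geometrically integral. Comparing the geometrically integral terms gives the result.
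\end{proof}

Call a sextic del Pezzo fibration $f\colon X\to\bP^1$ \emph{of type} $(*)$ if $(-K_X)^3=12$ and every closed point of its generic fiber has degree divisible by $6$. If $C_2$ and $C_3$ have genus $1$ and both Brauer classes are nonzero, then $X$ is of type $(*)$ by Theorem~\ref{theo:fukuoka} and Lemma~\ref{lemm:basic} (iv).

Write $H=-K_X$, and let $G$ be the class of a fiber. The higher direct images of $\cO(H)$ vanish, so $\cE=f_*\cO(H)$ is locally free of rank $7$ and commutes with base change. Moreover, $H$ is very ample on every fiber; see \cite{fujita} or \cite[Sect. 1.2]{fukuoka}.

\begin{lemm}\label{lemm:splitting}
If $X$ is of type $(*)$, then $\cE$ is isomorphic to
\[
\cO(1)^{\oplus2}\oplus\cO^{\oplus5}\qquad\text{or}\qquad\cO(2)\oplus\cO^{\oplus6}.
\]
In particular, $f$ and $|H|$ define a closed embedding $X\subset\bP^1\times\bP^8$.
\end{lemm}
\begin{proof}
Write $\cE=\bigoplus\cO(a_i)$ with $a_1\ge\dots\ge a_7$. Riemann--Roch gives $\chi(\cO(H))=H^3/2+3=9$, so $\sum a_i=2$. The $i$th summand defines a divisor $D_i\in|H-a_iG|$ containing no fiber. By Proposition~\ref{prop:covers} (i), each $D_i$ is geometrically integral. Hence $\Gamma=D_1\cap D_2$ is a curve.

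The generic fiber of $\Gamma$ has length $6$, so by $(*)$ it is a single reduced closed point of $S$. Since $H^1(S,\omega_S)=0$, the Koszul complex shows that the only anticanonical divisors of $S$ through this point are those in the pencil spanned by $D_1$ and $D_2$. So $D_3$ does not contain the horizontal component of $\Gamma$. It also has positive degree on every vertical curve. Therefore
\begin{equation}\label{eq:gamma}
0\le D_3.\Gamma=12-6(a_1+a_2+a_3),
\end{equation}
and if equality holds, then $\Gamma$ has no vertical component.

It follows that $a_4+\dots+a_7\ge0$, so $a_3\ge a_4\ge0$. Then \eqref{eq:gamma} forces $a_3=0$. Hence $a_4=\dots=a_7=0$ and $a_1+a_2=2$. The last assertion holds because $\cE$ is globally generated.
\end{proof}

\begin{lemm}\label{lemm:balanced}
Suppose $X$ is of type $(*)$, that $X(k)\neq\emptyset$, and that $\cE\simeq\cO(1)^{\oplus2}\oplus\cO^{\oplus5}$. Then $X$ is rational over $k$.
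\end{lemm}
\begin{proof}
Keep the notation of the preceding proof. Equality holds in \eqref{eq:gamma}, so the complete intersection $\Gamma$ is integral over $k$, and $H.\Gamma=0$. Any geometric curve contracted by $|H|$ has the form $\bP^1\times\{\mathrm{pt}\}$. Such a curve has degree $-1$ on $D_1$ and on $D_2$, so it lies in $\Gamma$. Thus $\Gamma_\kb$ consists of six disjoint sections with normal bundle $\cO(-1)^{\oplus2}$, and these are the only contracted curves.

The anticanonical model $Y$ of $X$ is therefore a Gorenstein Fano threefold of degree $12$. Its singularities are six ordinary double points, which form a single Galois orbit. We have $b_2(Y_\kb)=1$, and the image of a $k$-point of $X$ is a smooth point of $Y$.

By \cite{namikawa}, a complex Fano threefold with terminal Gorenstein singularities has unobstructed deformations and is smoothable. Both properties are unaffected by changing the ground field. So the versal deformation of $Y$ has a power series ring over $k$ as its base and, once algebraized using $\omega_Y^{-1}$, has smooth generic fiber. Since $k$ is infinite, we can restrict it to an arc not contained in the discriminant. This gives a flat projective family $\cY$ over $k[[s]]$ with special fiber $Y$, whose generic fiber $Y_\eta$ is a smooth Fano threefold of degree $12$.

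The vanishing cycles of a threefold node lie in degree $3$, so $Y_\eta$ has geometric Picard rank $1$. By Hensel's lemma, it has a $k((s))$-point. Thus $Y_\eta$ is rational by Theorem~\ref{theo:kp}, and $Y$ is rational by Corollary~\ref{coro:specialize}.
\end{proof}

\begin{prop}\label{prop:two}
If $X$ is of type $(*)$ and $X(k)\neq\emptyset$, then $X$ is rational over $k$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lemm:splitting} and~\ref{lemm:balanced}, we may assume $\cE\simeq\cO(2)\oplus\cO^{\oplus6}$. We will deform $X$ to a fibration with the other splitting type.

Let $D$ be the unique member of $|H-2G|$. It is geometrically integral, and $H^2.D=0$. So its image in $\bP^8$ is a geometrically integral curve $Q$, and $D=\bP^1\times Q$. Since $Q_F$ is an anticanonical divisor on $S$, the curve $Q$ has arithmetic genus $1$. A singular point of $Q$ would be unique, hence $k$-rational, and would give a section of $f$. So $Q$ is smooth. The normal bundle of $D$ is $N_D=\cO(-2)\boxtimes\cO_Q(1)$, and therefore
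\[
H^1(D,N_D)\neq0,\qquad H^2(D,N_D)=0.
\]

We use the logarithmic Akizuki--Nakano vanishing theorem in the form of \cite{ampw}: if $A$ is an ample $\bQ$-divisor whose fractional part is supported on a simple normal crossings divisor $D$, then
\[
H^q(X,\Omega^p_X(\log D)(-\lceil A\rceil))=0\qquad\text{for }p+q<\dim X.
\]
The divisor $A=H-\frac12D\equiv\frac12H+G$ is ample, and $\lceil A\rceil=-K_X$. Taking $p=q=1$ and applying Serre duality gives $H^2(X,T_X(-\log D))=0$. From the exact sequence
\[
0\longrightarrow T_X(-\log D)\longrightarrow T_X\longrightarrow N_D\longrightarrow0,
\]
we conclude that $H^2(X,T_X)=0$ and that $H^1(X,T_X)\to H^1(D,N_D)$ is surjective.

Choose a first-order deformation of $X$ with nonzero image in $H^1(D,N_D)$. The divisor $D$ does not lift to it. Since $H^2(X,T_X)$ and $H^2(X,\cO_X)$ vanish, this deformation extends to a smooth projective family $\cX$ over $k[[s]]$, to which all line bundles on $X$ lift. The map $f$ lifts as well, because $H^1(X,\cO(G))=0$. So the generic fiber $X_\eta$ is a sextic del Pezzo fibration over $k((s))$ of anticanonical degree $12$, and it has a rational point by Hensel's lemma. Every curve on $X_\eta$ specializes to a $1$-cycle on $X$ of the same degree over $\bP^1$. Hence $X_\eta$ is of type $(*)$.

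If $H-2G$ were effective on $X_\eta$, the closure of a member would be a flat family of divisors with special fiber $D$. This contradicts our choice of deformation. By Lemma~\ref{lemm:splitting}, $X_\eta$ therefore satisfies the hypotheses of Lemma~\ref{lemm:balanced} over $k((s))$. So $X_\eta$ is rational, and $X$ is rational by Corollary~\ref{coro:specialize}.
\end{proof}

\subsection{The rationality criterion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Suppose $X$ is $k$-rational. Then $X(k)\neq\emptyset$. If $\beta_m\neq0$, then $C_m$ has genus at most $1$ by Propositions~\ref{prop:covers} and~\ref{prop:irrational}. Its genus is not $0$, since $\beta_m$ would then be constant, contradicting Lemma~\ref{lemm:unramified} (ii).

Conversely, suppose the three conditions hold. If both classes vanish, then $X$ is rational by Lemma~\ref{lemm:basic} (iii). If exactly one is nonzero, then $X$ is rational by Proposition~\ref{prop:one}. If both are nonzero, then $X$ is of type $(*)$, and it is rational by Proposition~\ref{prop:two}. The final assertion of the theorem follows from Lemma~\ref{lemm:basic} (ii) and (iii).
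\end{proof}

Over the real numbers, the criterion becomes topological.

\begin{coro}
Let $X\to\bP^1$ be a sextic del Pezzo fibration over $\bR$. If $g(C_3)=1$, then $X$ is rational over $\bR$ if and only if $X(\bR)\neq\emptyset$. Otherwise, $X$ is rational over $\bR$ if and only if $X(\bR)\to\bP^1(\bR)$ is surjective.
\end{coro}
\begin{proof}
The Brauer group of a real curve is killed by $2$, so $\beta_2=0$. By Theorem~\ref{theo:main}, it remains to show that $\beta_3=0$ if and only if $X(\bR)\to\bP^1(\bR)$ is surjective. If $\beta_3=0$, there is a section. Conversely, if every real fiber has a real point, then $\beta_3$ vanishes at all real points of $C_3$ lying over smooth fibers, and so at all real points by continuity. By Witt's theorem \cite{witt}, a Brauer class on a smooth real curve that vanishes at every real point is zero.
\end{proof}

\end{document}
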